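\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{bigthm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{alg}{Algorithm}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\tow}{tow}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\Var}{Var}

\title{$(1-\eps)$-Approximate Weighted Matching in Linear Space in the\\ Random-Order Streaming and Robust Communication Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider maximum weight matching in an $n$-vertex graph whose edges arrive in a random order, or are split at random among communicating parties. Hashemi and Wrzos-Kaminska obtained the ratio $2/3-\eps$ in the first model and $5/6-\eps$ in the second. Very recently, Farhadi, Hajiaghayi and Mahdavi reached $1-\eps$ with a randomized streaming algorithm using $n(\log n)^{C_\eps}$ space.

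We give a deterministic single-pass $(1-\eps)$-approximation that uses $O_\eps(n)$ words, for general graphs with arbitrary weights. The dependence on $n$ is optimal, and the bound does not involve the ratio between the weights. The same guarantee holds in the robust communication model with any number of parties.

We also prove that the dependence on $\eps$ must be at least doubly exponential. For an absolute constant $c>0$, both models require $2^{2^{\eps^{-c}}}\cdot n$ bits, even on unweighted bipartite graphs. The previous lower bound, by Assadi and Behnezhad, was below a single exponential in $1/\eps$.
\end{abstract}

\section{Introduction}

A matching is a set of vertex-disjoint edges, and the maximum weight matching problem asks for a matching of the largest total weight. The problem has been central to the semi-streaming model since its introduction \cite{FKMSZ}. In this model an algorithm reads the edges of an $n$-vertex graph once and has $O(n\polylog n)$ memory. For adversarial edge orders, the ratio $1/2$ of the greedy algorithm is now known to be optimal, even without weights \cite{AJX}.

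Much more is possible when the order is uniformly random \cite{KMM}. For unweighted graphs, Bernstein \cite{Ber} achieved $2/3-\eps$, and Assadi and Behnezhad \cite{AB} went slightly above $2/3$. For weighted graphs, Gamlath et al.\ \cite{GKMS} were the first to beat $1/2$. Hashemi and Wrzos-Kaminska \cite{HW} then achieved $2/3-\eps$ in space $O(n\log n\log R)$, where $R$ is the ratio of the largest weight to the smallest. The state of the art is the recent work of Farhadi, Hajiaghayi and Mahdavi \cite{FHM}. Their randomized algorithm achieves $1-\eps$ with high probability in $O_\eps(n(\log n)^{C_\eps})$ space, where the exponent depends on $\eps$.

With the ratio settled, the remaining question is how much memory a $(1-\eps)$-approximation takes. Our first result removes all logarithmic factors, as well as the random bits. We write $\tow(h)$ for a tower of twos of height $h$.

\begin{bigthm}\label{thm:stream}
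For every $\eps>0$ there are a number $f\le\tow(\poly(1/\eps))$ and a deterministic single-pass algorithm that uses at most $f\cdot n$ words and has the following guarantee. If the edges of a weighted graph arrive in a uniformly random order, it outputs a $(1-\eps)$-approximate maximum weight matching with probability at least $1-f\exp(-n^{1/3}/f)$. It needs no advance knowledge of the weights or of the number of edges.
\end{bigthm}

The output alone can occupy $\Omega(n)$ words, so for fixed $\eps$ the space is optimal up to a constant factor.

We also study the robust communication model \cite{CCM}, in which each edge is handed to a random party and messages travel in one direction. With $k$ parties, the ratio $\frac23+\frac1{3k}-\eps$ was obtained in \cite{AzB} for unweighted graphs and in \cite{HW} for weighted graphs. The algorithm of \cite{FHM} gives $1-\eps$ with messages of size $O_\eps(n(\log n)^{C_\eps})$. Linear size is enough here too.

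\begin{bigthm}\label{thm:comm}
For every $\eps>0$ and any number of parties, there is a one-way robust protocol that uses $O_\eps(n)$ words of communication and computes a $(1-\eps)$-approximate maximum weight matching with probability $1-\exp(-\Omega_\eps(n^{1/3}))$.
\end{bigthm}

It is natural to ask whether $f$ can be made moderate. Assadi and Behnezhad \cite{AB} showed that accuracy $\eps=\Theta(1/\log n)$ requires $n^{1+\Omega(1/\log\log n)}$ space. This excludes a bound of $\exp(\eps^{-0.99})\cdot n\polylog n$. Since augmenting paths of length $O(1/\eps)$ suffice for a $(1-\eps)$-approximation, one might expect the truth to be singly exponential. We show that it is not.

\begin{bigthm}\label{thm:lower}
There is a constant $c>0$ such that the following holds for all sufficiently small $\eps>0$ and all $n\ge 2^{2^{1/\eps}}$. Every randomized two-party one-way robust protocol that finds a $(1-\eps)$-approximate maximum matching in unweighted bipartite $n$-vertex graphs with probability $2/3$ communicates at least
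\[2^{2^{\eps^{-c}}}\cdot n\]
bits. The same bound holds for the memory of a single-pass random-order streaming algorithm, even if it knows the number of edges.
\end{bigthm}

Consequently, the smallest error $\eps$ attainable in $O(n\polylog n)$ space lies between $(\log\log\log n)^{-O(1)}$ and $(\log^* n)^{-\Omega(1)}$. We do not determine the exact dependence on $\eps$: the gap between a double exponential and a tower remains open.

\subsection{Related Work}
The closest work is \cite{FHM}, and our algorithm has the same outline. Both use a short prefix of the stream to fix rules for keeping later edges. Both are guided by vertex prices that are local functions of a sparse graph, most of which has not yet arrived. Section~\ref{sec:overview} explains where the algorithms differ.

Reductions to bounded weights appear in \cite{GP,BDL,BCD}, and we use the one from \cite{BCD}. Lower bounds for matching from Ruzsa--Szemer\'edi graphs go back to Goel, Kapralov and Khanna \cite{GKK}, and were adapted to random partitions in \cite{AB}. For several passes over an adversarial stream, see \cite{LNNS} and the references there.

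\section{Technical Overview}\label{sec:overview}

\subsection{Prices That Depend on the Future}
Suppose that the weights are small integers. The algorithm runs a constant number of rounds near the start of the stream. Round $t$ has a price $y^t_v$ for each vertex, and it aims to keep enough of the edges $uv$ with $w_{uv}>y^t_u+y^t_v$. The prices are then updated by a step of online gradient descent \cite{Zin}.

The edges kept by a round are of two kinds. Some form a graph on which we can spread a fractional matching very thinly. The others form a graph of bounded degree, on which a local algorithm finds a distribution over integral matchings. A combination of the two nearly satisfies the blossom inequalities, much as in \cite{AzB,HW}. This replaces the random bipartitions that \cite{FHM} use for non-bipartite graphs.

The edges of the second kind keep arriving until the stream ends. So the prices are well defined, but the algorithm cannot compute them when it needs them.

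\subsection{Extrapolating from Prefixes}
What the algorithm can compute is the price that $v$ would have if the stream stopped after a further $p$-fraction of the edges, for small $p$. The expectation of any function of this price is a polynomial in $p$. We show that this polynomial is bounded on a complex disc centred at $p=1$, regardless of the degrees in the graph. Its value at $p=1$ is therefore close to a fixed linear combination of its values at small $p$. The idea resembles estimators for the number of unseen species \cite{OSW}. The resulting estimate is useless for one vertex, but it is accurate when summed over a large constant number of vertices.

\subsection{A Constant Number of Greedy Steps}
After unfolding the graph in the spirit of \cite{KLST,BDL}, each round faces an unweighted problem. It must keep enough edges inside an unknown set of \emph{true} nodes, and it can only estimate how many true neighbours a node has. The sampling lemma of \cite{FHM} solves such a problem by passing through the degree scales one by one.

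We instead build a greedy subgraph of maximum degree $B$ from a short window of the stream, and then delete the nodes that appear to have many true neighbours in it. If many true nodes reach degree $B$, then either we have stored many useful edges or many false nodes get deleted. The latter can happen only a constant number of times, as in the container argument of Kleitman and Winston \cite{KW}. Few edges remain between nodes of degree below $B$, and we keep all of them. Every error is measured as a small fraction of the matching number. We never need a union bound over the vertices, so $B$ can be a constant.

\subsection{Hiding a Bit from Alice}
The lower bound of \cite{AB} uses a gadget that either matches a given vertex or leaves it free. A gadget of size $O(L)$ hides this bit from Alice except with probability $2^{-L}$. We show how to replace $L$ by $L^{1.04}$ while multiplying the size per controlled vertex by only a constant.

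To do so, we construct a graph on about $2^{L/2}$ vertices and two distributions on its vertex subsets. One typically induces almost no matching, and the other a nearly perfect one. Yet they agree exactly on any $L^{\Omega(1)}$ vertices. If each vertex is controlled by an old gadget, Alice must break $L^{\Omega(1)}$ gadgets to learn anything. Repeating this $\Theta(\log(1/\eps))$ times gives the double exponential. The distributions come from random linear forms on the hypercube with matching moments, an idea used for monotonicity testing in \cite{CDST}.

\section{Notation and Preliminaries}
Graphs are simple, have vertex set $V=[n]$ and have positive weights. We write $\mu(G)$ for the largest size of a matching and $\mu_w(G)$ for the largest weight. A word holds $O(\log n)$ bits or one edge weight.

\subsection{Models}
\begin{description}
\item[Random-order streams.] The graph is fixed, and its edges are presented once, in a uniformly random order.
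\item[Robust communication.] Each edge goes to an independent, uniformly random party. The parties act in order, each sending one message to the next, and the last one outputs a matching of the graph. The cost is the length of the longest message. Two parties are called Alice and Bob.
\end{description}

\subsection{Approximate Blossom Inequality}
The following is a standard consequence of Edmonds' description of the matching polytope; see \cite{AzB,HW}.
\begin{proposition}\label{prop:blossom}
Let $x$ be a fractional matching of $G$ with $\sum_{e\in G[S]}x_e\le\lfloor|S|/2\rfloor$ whenever $|S|\le1/\eps$. Then $\mu_w(G)\ge(1-\eps)\sum_e w_ex_e$.
\end{proposition}

\subsection{Local Matchings}
Near-optimal matchings in bounded-degree graphs can be computed locally \cite{NO}; see also \cite{FHM}. Appendix~\ref{app:local} proves the form that we need.
\begin{lemma}\label{lem:local}
For integers $\Delta,k\ge1$ there are a radius $r(\Delta,k)\le(\Delta+1)^{O(k^2)}$ and a deterministic rule with the following property. Given a graph $X$ of maximum degree at most $\Delta$ with positive edge values $c$, the rule returns a convex combination $z$ of matchings of $X$ with $\sum_ec_ez_e\ge(1-1/k)\mu_c(X)$. Each $z_e$ is determined by the edges and values within distance $r(\Delta,k)$ of $e$.
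\end{lemma}

\subsection{Concentration Inequalities}
We use the Chernoff--Hoeffding bounds, with and without replacement, and McDiarmid's bounded differences inequality. We also use the Efron--Stein inequality: if $F$ contains each element of a finite set independently, then
\begin{equation}\label{eq:ES}
\Var g(F)\le\E\sum_{e\in F}\bigl(g(F)-g(F\setminus\{e\})\bigr)^2 .
\end{equation}
See \cite{BLM} for these inequalities. The next lemma compares a prefix with an independent sample.
\begin{lemma}\label{lem:couple}
Give $m$ items independent uniform times in $[0,1]$. Let $P$ be the first $\ell$ items, where $|\ell/m-p|\le\zeta$, and let $P^*$ be the items with time at most $p$. For a fixed set $X$ of at most $N$ items, $|X\cap(P\triangle P^*)|\le8\zeta N$ except with probability $2e^{-2\zeta^2m}+e^{-\zeta N}$.
\end{lemma}
\begin{proof}
By Hoeffding's bound, all of $P\triangle P^*$ has times in $[p-2\zeta,p+2\zeta]$ except with probability $2e^{-2\zeta^2m}$. Apply the Chernoff bound to the number of items of $X$ in this interval.
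\end{proof}

\section{$(1-\eps)$-Approximation in Random-Order Streams}\label{sec:stream}
In this section we prove Theorem~\ref{thm:stream}. Section~\ref{sec:red} reduces it to bounded weights, and Section~\ref{sec:extra} proves the extrapolation lemma. We describe the algorithm in Section~\ref{sec:alg} and analyse it in Sections~\ref{sec:space} and~\ref{sec:approx}. Throughout, $1/\eps\ge2$ is an integer.

\subsection{Reduction to Bounded Integral Weights}\label{sec:red}
\begin{proposition}\label{prop:bounded}
For all $\eps$ and $W$ there are $f\le\tow(\poly(W/\eps))$ and a deterministic algorithm as follows. Its input is a random-order stream of $m$ items. Some items are the edges of a graph $G$ with weights in $[W]$, and the others are irrelevant. The algorithm is given a number $m'\in[m,(1+1/f)m]$, and it skips the first $m'/f$ items. For every $\mu$ with $\mu(G)\le\mu\le m$, except with probability $fe^{-\mu/f}$, it uses at most $f\mu$ words and stores a subgraph $K$ with
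\[\mu_w(K)\ge(1-2\eps)\mu_w(G)-11\eps\mu .\]
\end{proposition}

Put $\rho=1/\eps$. For $j\in\mathbb Z$, let the \emph{class} $G_j$ consist of the edges with weight in $[\rho^{j-1},\rho^{j+2})$. The next lemma is a version of the matching composition lemma of \cite{BCD}. We include a proof in Appendix~\ref{app:comp}.

\begin{lemma}\label{lem:comp}
If each $T_j$ is a $(1-\eps')$-approximate maximum weight matching of $G_j$, then $\mu_w(\bigcup_jT_j)\ge(1-16\eps-10\eps')\mu_w(G)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:stream}, given Proposition~\ref{prop:bounded}]
Within $G_j$, round each weight $w$ to $\lfloor w/\rho^{j-2}\rfloor$. The rounded weights lie in $[W]$ for $W=\rho^4$, and rounding costs a factor of at most $1-\eps$. Let $f$ be given by Proposition~\ref{prop:bounded}, and let $\mu_0=\lceil n^{1/3}\rceil$. We store the first $2fn$ edges, so we may assume $m>2fn$.

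To \emph{retire} a class means to discard its data and ignore it from then on. We retire $G_j$ once an edge of weight at least $n\rho^{j+3}$ has arrived. Then only $O(\log n)$ classes hold data at any time.

\emph{Classes with small matchings.} For each class and each rounded weight, keep an arriving edge if both its endpoints have at most $2\mu_0$ kept edges of that class and weight. Stop after $6\mu_0^2$ such edges. This takes $O(W\mu_0^2\log n)=O(Wn)$ words in total.

If $\mu(G_j)\le\mu_0$, then $G_j$ has a vertex cover of size $2\mu_0$, so the limit is never exceeded. The kept edges then contain an optimal matching for the rounded weights. Indeed, a discarded edge of an optimal matching has an endpoint with $2\mu_0+1$ kept edges of the same weight. One of them leads to an unmatched vertex and can replace the discarded edge.

\emph{The other classes.} For each guess $m'=\lceil(1+\frac1{2f})^i\rceil$, run the algorithm of Proposition~\ref{prop:bounded} on every class. A guess is needed only between positions $m'/f$ and $m'$, so $O(f\log f)$ guesses are active at a time. Each guess has a budget of $Cfn$ words, for a large absolute constant $C$. Whenever it would exceed the budget, it retires its lightest class holding data, together with all lighter classes. The space bound thus always holds. At the end we output a maximum weight matching among all stored edges.

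Fix a guess in $[m,(1+1/f)m]$, and apply Proposition~\ref{prop:bounded} to each nonempty class with $\mu=\max\{\mu(G_j),\mu_0\}$. All applications succeed, except with probability $3n^2fe^{-\mu_0/f}$. Then each class that is never retired has a $(1-14\eps)$-approximate matching among the stored edges.

Suppose that the budget forces this guess to retire $G_{j_0}$. Each class uses at most $f(\mu(G_j)+\mu_0)$ words, so $\sum_{j\ge j_0}\mu(G_j)\ge4n$ if $C$ is large. The first four terms add up to at most $2n$, and $\mu(G_j)\le\mu_w(G)/\rho^{j-1}$. Hence $2n\le2\mu_w(G)/\rho^{j_0+3}$. So under either retirement rule, every edge of a retired class weighs at most $\eps\mu_w(G)/n$.

Apply Lemma~\ref{lem:comp}, using optimal matchings for the retired classes, and drop their edges from the resulting matching. This loses at most $\eps\mu_w(G)$ and leaves a $(1-O(\eps))$-approximation among the stored edges. Rescaling $\eps$ and enlarging $f$ proves the theorem.
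\end{proof}

\subsection{The Extrapolation Lemma}\label{sec:extra}
For a finite set $X$, call a function $g$ on the subsets $F\subseteq X$ \emph{$q$-light} if it is computed by a decision tree that asks questions ``is $e\in F$?'' and receives at most $q$ positive answers on every path. The number of negative answers is not restricted. Let $X_p$ contain each element of $X$ independently with probability $p$.

\begin{lemma}\label{lem:extra}
For all $q\ge1$ and $\delta,\xi\in(0,1/2]$ there are $p_1,\dots,p_J\in[\delta/2,\delta]$ and reals $\lambda_1,\dots,\lambda_J$ with $J+\sum_j|\lambda_j|\le\exp(\poly(q/(\delta\xi)))$ such that, for every $X$ and every $q$-light $g:2^X\to[0,1]$,
\[\Bigl|g(X)-\sum_j\lambda_j\,\E g(X_{p_j})\Bigr|\le\xi .\]
\end{lemma}
\begin{proof}
We may assume that no path repeats a question. Let $a(l)\le q$ and $b(l)$ be the numbers of positive and negative answers leading to a leaf $l$. Then
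\[\Phi(s):=\E g(X_{1-s})=\sum_l g(l)(1-s)^{a(l)}s^{b(l)}\]
is a polynomial with $\Phi(0)=g(X)$. Put $\tau=1-\delta/4$. For complex $s$ with $|s|=\tau$,
\[|\Phi(s)|\le\sum_l2^{a(l)}\tau^{b(l)}\le\Bigl(\frac2{1-\tau}\Bigr)^q\sum_l(1-\tau)^{a(l)}\tau^{b(l)}=(8/\delta)^q .\]

Let $J=\lceil\frac4\delta(q\ln\frac8\delta+\ln\frac1\xi)\rceil$, $p_j=\frac\delta2(1+\frac jJ)$ and $s_j=1-p_j$. The Blaschke product
\[\Pi(s)=\prod_{j=1}^J\frac{\tau(s-s_j)}{\tau^2-s_js}\]
has modulus $1$ on $|s|=\tau$, and $|\Pi(0)|=\prod_j(s_j/\tau)\le(1-\delta/4)^J$. Set $\lambda_j=-\Pi(0)/(s_j\Pi'(s_j))$. By the residue theorem,
\[\Phi(0)-\sum_j\lambda_j\Phi(s_j)=\frac1{2\pi i}\oint_{|s|=\tau}\frac{\Phi(s)\Pi(0)}{s\,\Pi(s)}\,ds .\]
The right side has modulus at most $(8/\delta)^q(1-\delta/4)^J\le\xi$. Finally, $s_j\ge1/2$ and $|\Pi'(s_j)|\ge\prod_{i\ne j}|s_i-s_j|$, so $|\lambda_j|\le2(2J/\delta)^J$.
\end{proof}

\subsection{The Algorithm for Bounded Weights}\label{sec:alg}
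We now turn to Proposition~\ref{prop:bounded}.

\begin{defn}[Parameters]
Let $k=W/\eps$, and set
\begin{gather*}
I=100k^2,\qquad\gamma=\frac1{150k^2},\qquad\beta=\frac\gamma{2k},\qquad\kappa=\frac k\beta,\qquad\omega=1+\kappa Ik,\\
\eta=\frac\eps{8\omega^2},\qquad T=\frac{2k}\eta,\qquad\delta=\frac1{4kTI}.
\end{gather*}
\end{defn}
These numbers and their inverses are at most $\poly(k)$. Round $t$ also uses two degree bounds $B_t$ and $D_t$, which we fix in \eqref{eq:BD} below.

A \emph{node} is a pair $(v,a)$ with $v\in V$ and $a\in\{\eps,2\eps,\dots,W\}$, so each vertex has $k$ nodes. A \emph{copy} of an edge $e=uv$ is a pair of nodes $\{(u,a),(v,b)\}$ with $a+b+\eps\le w_e$. A \emph{window} is a block of $\lfloor\delta m'\rfloor$ consecutive items.

\begin{alg}\label{alg:main}
Skip one window. Then run rounds $t=1,\dots,T$ as follows.
\begin{enumerate}
\item Let $A$ be the set of all nodes.
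\item For $i=1,\dots,I$, read two windows.
\begin{enumerate}
\item \emph{Greedy window.} Start with an empty graph $H_{t,i}$ on the nodes. Call a node \emph{available} if it lies in $A$ and has degree below $B_t$ in $H_{t,i}$. When an edge arrives that has a copy with both ends available, store the edge and add the lexicographically first such copy to $H_{t,i}$. Let $O_{t,i}$ be the set of nodes available at the end of the window.
\item \emph{Estimation window.} Compute the estimates $\hat d(\nu)$ defined in \eqref{eq:est}. Delete from $A$ every node $\nu$ with $\hat d(\nu)\ge2\gamma B_t$.
\end{enumerate}
\item From now until the stream ends, in parallel with the later rounds, store every edge that has a copy with both ends in $O_{t,i}$ for some $i$. Call the set of these edges $R_t$.
\end{enumerate}
The graph $K$ consists of all stored edges.
\end{alg}

The sets $A$ and $O_{t,i}$ are stored through their complements, which contain only nodes of positive degree in some $H_{t,i}$. Note that for a fixed $G$, the set $R_t$ is determined at the end of round $t$, although the algorithm has not seen it yet.

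\paragraph{Prices.} Let $\bar R_t$ be obtained from $R_t$ by removing all edges at vertices of degree greater than $D_t$. Start with $y^1=0$. Given $y^t$, make the following definitions.
\begin{itemize}
\item A node $(v,a)$ is \emph{true} in round $t$ if $y^t_v\le a$, and \emph{false} otherwise.
\item The \emph{profit} of $e=uv$ is $c^t_e=w_e-y^t_u-y^t_v$. A copy with two true ends is called true, and its edge has profit at least $\eps$.
\item The vector $z^t$ is the output of Lemma~\ref{lem:local}, with parameters $D_t$ and $k$, on the edges of $\bar R_t$ with positive profit and with values $c^t$.
\item We set $s^t_e=\kappa/B_t$ if some $H_{t,i}$ contains a true copy of $e$, and $s^t_e=0$ otherwise.
\end{itemize}
Finally, let $x^t=z^t+s^t$ and
\begin{equation}\label{eq:update}
\ell^t_v=\sum_{e\ni v}x^t_e,\qquad y^{t+1}_v=\max\{0,\;y^t_v+\eta(\ell^t_v-1)\}.
\end{equation}
A vertex meets at most $IkB_t$ edges with a copy in $H_{t,1},\dots,H_{t,I}$. Hence $\ell^t_v\le\omega$.

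\paragraph{Estimates.} Consider the start of an estimation window in round $t$. Let $X$ be the set of edges of $R_1\cup\dots\cup R_{t-1}$ that have not arrived yet. For $F\subseteq X$, let $y^t(F)$ be the result of the recursion above when the edges of $X\setminus F$ are removed from $R_1,\dots,R_{t-1}$. The graphs $H_{\tau,i}$ are left unchanged. Thus $y^t=y^t(X)$, and the algorithm can compute $y^t(F)$ once it has seen $F$. Put
\[\Delta_t=2+\sum_{\tau<t}(IkB_\tau+D_\tau+1),\qquad r_t=\sum_{\tau<t}(r(D_\tau,k)+2),\qquad q_t=\Delta_t^{r_t+4}.\]

\begin{lemma}\label{lem:light}
Each function $F\mapsto y^t_v(F)$ is $q_t$-light. Adding one edge to $F$, or removing one, changes $y^t_v(F)$ for at most $q_t$ vertices $v$.
\end{lemma}
\begin{proof}
Let $\bar R_\tau(F)$ be the version of $\bar R_\tau$ used to define $y^t(F)$. Let $\Gamma(F)$ be the union, over $\tau<t$, of $\bar R_\tau(F)$ and the edges with a copy in some $H_{\tau,i}$. Its degrees are at most $\Delta_t$. By induction, $y^t_v(F)$ is determined by the edges of these graphs at the vertices within distance $r_t$ of $v$ in $\Gamma(F)$. There are at most $\Delta_t^{r_t+1}$ such vertices.

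To list the edges of $\bar R_\tau(F)$ at a vertex $u$, query the edges of $R_\tau\cap X$ at $u$ until $D_\tau+1$ are found or none remain. If $u$ has degree at most $D_\tau$, do the same at each of its neighbours. Summed over $\tau$, this takes at most $\Delta_t^2$ positive answers. The first claim follows.

Changing one edge of $F$ changes at most $2D_\tau+1$ edges of $\bar R_\tau(F)$. The changed edges have at most $4\Delta_t$ endpoints in total, and only vertices within distance $r_t$ of these endpoints are affected.
\end{proof}

Take $J$, $p_j$ and $\lambda_j$ from Lemma~\ref{lem:extra} with parameters $(q_t,\delta,\gamma/2)$, and let $\Lambda_t=1+\sum_j|\lambda_j|$. Set
\begin{equation}\label{eq:BD}
B_t=\Bigl\lceil\frac{64k^2I\Lambda_t^2q_t^2}{\gamma^2}+\frac\kappa{\eps^3}\Bigr\rceil,\qquad D_t=\frac{32Ik^2B_t}\delta .
\end{equation}
Suppose that $m_0$ items precede the window. Let $F_j$ be the set of edges of $X$ among its first $\lfloor p_j(m'-m_0)\rfloor$ items. For a node $\nu$, let $g_\nu(F)$ be the number of neighbours $(v,b)$ of $\nu$ in $H_{t,i}$ with $y^t_v(F)\le b$. Then $d(\nu):=g_\nu(X)$ is the number of true neighbours of $\nu$, and our estimate of it is
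\begin{equation}\label{eq:est}
\hat d(\nu)=\sum_j\lambda_j\,g_\nu(F_j).
\end{equation}

The parameters of round $t$ exceed those of round $t-1$ by a bounded number of exponentiations. Since $T=\poly(k)$, all of them are at most $\tow(\poly(k))$. From now on, a \emph{constant} is a quantity independent of the input such that it and its inverse obey this bound. The prices and estimates are rationals of constant bit length, and each is computed from a constant number of stored edges.

\subsection{Space Usage and Accuracy of the Estimates}\label{sec:space}
Call an event \emph{likely} if it fails with probability at most $fe^{-\mu/f}$ for a constant $f$. We take $f$ sufficiently large in terms of the other constants. We may assume $m\ge\mu\ge f$, since otherwise Proposition~\ref{prop:bounded} claims nothing. Fix a vertex cover $C$ of $G$ with $|C|\le2\mu$.

\begin{lemma}\label{lem:size}
We always have $|H_{t,i}|\le2kB_t\mu$. It is likely that $|R_t|\le16IkB_t\mu/\delta$, in which case at most $\mu/k$ vertices have degree greater than $D_t$ in $R_t$.
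\end{lemma}
\begin{proof}
The nodes of the vertices in $C$ cover $H_{t,i}$, which gives the first bound.

During a greedy window, call an unseen edge \emph{eligible} if it has a copy with both ends available. The set of eligible edges only shrinks, and every eligible edge that arrives enlarges $H_{t,i}$. Let $Z=16kB_t\mu/\delta$. While more than $Z$ edges are eligible, the next item is eligible with conditional probability at least $Z/m$.

The window has at least $\delta m/2$ items. So the probability that more than $Z$ eligible edges remain at its end is at most the probability that a binomial variable of mean at least $8kB_t\mu$ is at most $2kB_t\mu$. This is at most $e^{-\mu}$. Summing over $i$ bounds $|R_t|$, and then $2|R_t|/D_t\le\mu/k$.
\end{proof}

This proves the space bound in Proposition~\ref{prop:bounded}. Call a node \emph{misjudged} in an estimation window of round $t$ if $|\hat d(\nu)-d(\nu)|>\gamma B_t$.

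\begin{lemma}\label{lem:misjudged}
It is likely that every estimation window has at most $\mu/(kI)$ misjudged nodes.
\end{lemma}
\begin{proof}
Condition on the stream before the window. This fixes $H=H_{t,i}$, $X$ and $y^t$. By Lemma~\ref{lem:size}, we may assume $|X|\le N$, where $N$ is a constant multiple of $\mu$. Generate the remaining order from independent uniform times, and let $F_j^*$ be the set of edges of $X$ with time at most $p_j$. We first analyse the estimates $d^*(\nu)=\sum_j\lambda_jg_\nu(F_j^*)$. We drop the subscript $t$.

The function $g_\nu$ is a sum of $\deg_H(\nu)\le B$ indicators, each of them $q$-light. So $|\E d^*(\nu)-d(\nu)|\le\gamma B/2$ by Lemma~\ref{lem:extra}.

The indicators belong to distinct vertices, because $H$ holds at most one copy of each edge. By Lemma~\ref{lem:light}, removing one edge from $F$ changes $g_\nu(F)$ by at most $q$. Moreover, an indicator can change only if the removed edge was one of its at most $q$ positive answers. Therefore
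\[\sum_{e\in F}\bigl(g_\nu(F)-g_\nu(F\setminus\{e\})\bigr)^2\le q^2\deg_H(\nu).\]
By \eqref{eq:ES} and the triangle inequality for standard deviations, $\Var d^*(\nu)\le\Lambda^2q^2\deg_H(\nu)$. By Chebyshev's inequality, the expected number of nodes misjudged by $d^*$ is at most
\[\sum_\nu\frac{4\Lambda^2q^2\deg_H(\nu)}{\gamma^2B^2}\le\frac{16k\Lambda^2q^2\mu}{\gamma^2B}\le\frac\mu{4kI}.\]

Changing one edge in one of the $J$ samples changes at most $q$ prices, and hence at most $qkB$ estimates. So changing the time of one edge of $X$ changes the number of misjudged nodes by at most $JqkB$. By McDiarmid's inequality, it is likely that $d^*$ misjudges at most $\mu/(2kI)$ nodes.

It remains to pass from $F_j^*$ to $F_j$. Let $\zeta$ be the constant with $8\zeta N\cdot JqkB=\mu/(2kI)$. At least $m/2$ items remain, and $m'\le(1+1/f)m$. So for large $f$, the prefix defining $F_j$ is a $(p_j\pm\zeta)$-fraction of the remaining items. By Lemma~\ref{lem:couple}, it is likely that $|F_j\triangle F_j^*|\le8\zeta N$ for all $j$. Then $\hat d$ and $d^*$ differ on at most $\mu/(2kI)$ nodes.
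\end{proof}

\subsection{The Approximation Guarantee}\label{sec:approx}
All the windows lie within the first $m/k$ items. It is likely that they contain at most $2\mu/k$ edges of a fixed maximum weight matching. The remaining edges of that matching form a matching $M$ that arrives after round $T$ and satisfies
\begin{equation}\label{eq:late}
w(M)\ge\mu_w(G)-2\eps\mu .
\end{equation}
We assume this and the events of Lemmas~\ref{lem:size} and~\ref{lem:misjudged}. The rest of the argument is deterministic.

\begin{lemma}\label{lem:prices}
For all $t$ and $v$ we have $y^t_v\le W+1$. Every round has at most $12k\mu$ false nodes.
\end{lemma}
\begin{proof}
Only edges of positive profit carry mass in $x^t$, so $\ell^t_v=0$ when $y^t_v\ge W$. Since $\eta\omega\le1$, the first claim follows.

Let $\Psi^t=\sum_{v\notin C}y^t_v-\sum_{v\in C}y^t_v$. By \eqref{eq:update},
\[\eta(\ell^t_v-1)\le y^{t+1}_v-y^t_v\le\eta\ell^t_v-\min\{\eta,y^t_v\}\le\eta\ell^t_v-\frac{\eta y^t_v}{W+1}.\]
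As $C$ is a vertex cover, $\sum_{v\notin C}\ell^t_v\le\sum_{v\in C}\ell^t_v$. Use the upper bound above for $v\notin C$ and the lower bound for $v\in C$. This gives $\Psi^{t+1}\le(1-\frac\eta{W+1})\Psi^t+\eta|C|$. By induction $\Psi^t\le(W+1)|C|$, and so $\sum_vy^t_v\le3(W+1)|C|\le12W\mu$. Finally, a vertex $v$ has at most $y^t_v/\eps$ false nodes.
\end{proof}

\begin{lemma}\label{lem:round}
In every round, $\sum_ec^t_ex^t_e\ge w(M)-\sum_vy^t_v-8\eps\mu$.
\end{lemma}
\begin{proof}
We drop $t$ from the notation. Every term $c_es_e$ and $c_ez_e$ is nonnegative. If $H_1,\dots,H_I$ together contain at least $\beta B\mu$ true copies, then $\sum_ec_es_e\ge\eps\kappa\beta\mu=W\mu\ge w(M)$, and we are done. So assume that they contain fewer.

Suppose that at least $\mu/k$ true nodes have degree $B$ in $H_i$. True copies contribute at most $2\beta B\mu\le B\mu/(2k)$ to the degrees of these nodes. So at least $B\mu/(2k)$ edges of $H_i$ join a true node to a false one. The false nodes with $d(\nu)<3\gamma B$ account for at most $12k\mu\cdot3\gamma B\le B\mu/(4k)$ of these edges. Hence at least $\mu/(4k)$ false nodes have $d(\nu)\ge3\gamma B$. Each of them is deleted from $A$ unless it is misjudged, so at least $\mu/(8k)$ false nodes are deleted in iteration $i$.

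By Lemma~\ref{lem:prices}, this happens in at most $96k^2<I$ iterations. Fix an iteration $i$ in which fewer than $\mu/k$ true nodes reach degree $B$.

A true node is deleted only if it is misjudged or meets at least $\gamma B$ true copies. Over the whole round, there are at most $\mu/k$ nodes of the first kind and at most $2\beta\mu/\gamma=\mu/k$ of the second. So at most $3\mu/k$ true nodes lie outside $O_i$.

Now let $e=uv\in M$ have $c_e\ge3\eps$. Round $y_u$ and $y_v$ up to positive multiples $a$ and $b$ of $\eps$. Then $\{(u,a),(v,b)\}$ is a true copy of $e$. By the previous paragraph and Lemma~\ref{lem:size}, all but $4\mu/k$ such edges $e$ lie in $\bar R$. They form a matching of profit at least
\[\sum_{e\in M}c_e-3\eps\mu-\frac{4W\mu}k\ge w(M)-\sum_vy_v-7\eps\mu .\]
Passing to $z$ loses at most $W\mu/k=\eps\mu$, by Lemma~\ref{lem:local}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bounded}]
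Let $\bar x=\frac1T\sum_tx^t$, which is supported on $K$. We first bound its weight. By \eqref{eq:update},
\[\eta\,y^{t+1}_v(\ell^t_v-1)=y^{t+1}_v(y^{t+1}_v-y^t_v)\ge\tfrac12\bigl((y^{t+1}_v)^2-(y^t_v)^2\bigr),\]
so $\sum_ty^{t+1}_v(\ell^t_v-1)\ge0$. The total increase of $y_v$ is at most $\eta\sum_t\ell^t_v$, and its total decrease is no larger. Since $|\ell^t_v-1|\le\omega$ and $\sum_v\ell^t_v\le2\omega|C|\le4\omega\mu$, we obtain
\[\sum_t\sum_vy^t_v(\ell^t_v-1)\ge-2\eta\omega\sum_t\sum_v\ell^t_v\ge-8\eta\omega^2\mu T=-\eps\mu T .\]
We have $\sum_ew_ex^t_e=\sum_ec^t_ex^t_e+\sum_vy^t_v\ell^t_v$. Averaging Lemma~\ref{lem:round} over $t$ and using \eqref{eq:late} gives
\[\sum_ew_e\bar x_e\ge w(M)-9\eps\mu\ge\mu_w(G)-11\eps\mu .\]

Next we check feasibility. By \eqref{eq:update} and Lemma~\ref{lem:prices}, $\eta\sum_t(\ell^t_v-1)\le y^{T+1}_v\le2W$. So $\sum_{e\ni v}\bar x_e\le1+\eps$. Each $z^t$ is a convex combination of matchings, and $s^t_e\le\eps^3$ by \eqref{eq:BD}. Hence a set $S$ with $2\le|S|\le1/\eps$ spans mass at most $\lfloor|S|/2\rfloor+\eps$ in $\bar x$. Proposition~\ref{prop:blossom}, applied to $\bar x/(1+\eps)$, completes the proof.
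\end{proof}

\section{Upper and Lower Bounds in the Robust Communication Model}\label{sec:comm}
If each party orders its own edges at random, the concatenation is a uniformly random order of all edges. The parties can therefore run a streaming algorithm by passing on its memory. This proves Theorem~\ref{thm:comm}. It also shows that the streaming part of Theorem~\ref{thm:lower} follows from the two-party part, provided that Alice may know the number of edges.

In the rest of this section all graphs are unweighted and bipartite, and we reuse letters from Section~\ref{sec:stream}. Logarithms are to base two.

\subsection{Switches}
Let $F$ be a bipartite graph with a set $P$ of \emph{ports} on one side. For a given integer $s\ge1$, define
\[\gain(F)=\min\{s,\;\mu(F-P)+|P|-\mu(F)\}.\]
Suppose that we add $j\le s$ new vertices and join them to all ports. A vertex cover must contain all the new vertices or all the ports. So by K\H{o}nig's theorem, the matching number becomes
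\begin{equation}\label{eq:gain}
\mu(F)+\min\{j,\gain(F)\}.
\end{equation}

\begin{defn}[Switch]
An \emph{$(N,s,\eta,L)$-switch} consists of $N$ vertices with a fixed bipartition and fixed ports, and two distributions, \emph{open} and \emph{closed}, over graphs on them with a fixed number of edges. We require the following.
\begin{enumerate}
\item $\E\gain(F)\le\eta s$ if $F$ is open, and $\E\gain(F)\ge(1-\eta)s$ if $F$ is closed.
\item If each edge of $F$ is kept independently with probability $1/2$, the two resulting distributions have total variation distance at most $2^{-L}$.
\end{enumerate}
\end{defn}

Our starting point is a variant of the XOR gadget of \cite{AB}.

\begin{lemma}\label{lem:base}
For every integer $L\ge1$ there is a $(12L+3,1,0,L)$-switch.
\end{lemma}
\begin{proof}
Let $l=3L$ and take bits $b_1,\dots,b_l$. For $i\in[l]$ and $a\in\{0,1\}$, add the edges $v_{i-1,a}u_{i,a\oplus b_i}$ and $u_{i,a}v_{i,a}$. Attach a leaf to $v_{0,1}$, and let $v_{l,0}$ be the only port.

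The graph consists of two paths, one with an odd number of vertices and one with an even number. The port is an end of the odd path if $\bigoplus_ib_i=0$, and then the gain is $1$. Otherwise it is an end of the even path and the gain is $0$. Choose the bits uniformly subject to the required parity. The sample carries no information on the parity unless it contains, for every $i$, one of the two edges that depend on $b_i$. This has probability $(3/4)^{3L}\le2^{-L}$.
\end{proof}

Switches let us turn the vertices of another graph on and off. Fix an $(N,s,\eta,L)$-switch, a bipartite graph $\Gamma$ and a set $U\subseteq V(\Gamma)$. The \emph{blow-up} of $\Gamma$ consists of $s$ disjoint copies of $\Gamma$, and the $s$ copies of a vertex $v$ form its \emph{bundle}. Let $X$ be a spanning subgraph of the blow-up, and let $X[U]$ be its restriction to the bundles of $U$.

For each $v$, independently draw a switch graph $F_v$, open if $v\in U$ and closed otherwise. Join the bundle of $v$ to all ports of $F_v$. Call the resulting bipartite graph $G(X,U)$, and put
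\[b=\sum_v\mu(F_v)+s|V(\Gamma)\setminus U|,\qquad\Err=\sum_{v\in U}\gain(F_v)+\sum_{v\notin U}(s-\gain(F_v)).\]
Note that $\E\Err\le\eta s|V(\Gamma)|$.

\begin{lemma}\label{lem:attach}
We have $\mu(G(X,U))\ge b+\mu(X[U])-\Err$. Every matching $M$ of $G(X,U)$ satisfies $|M|\le b+|M\cap X[U]|+\Err$.
\end{lemma}
\begin{proof}
For the first claim, take a maximum matching of $X[U]$ and apply \eqref{eq:gain} to the bundles outside $U$. For the second, let $j_v$ be the number of vertices in the bundle of $v$ covered by $M\cap X$. By \eqref{eq:gain},
\[|M|\le|M\cap X|+\sum_v\mu(F_v)+\sum_{v\in U}\gain(F_v)+\sum_{v\notin U}(s-j_v).\]
Now use $|M\cap X|-\sum_{v\notin U}j_v\le|M\cap X[U]|$.
\end{proof}

\subsection{Indistinguishable Subsets of the Hypercube}
For a bipartite graph $\Gamma$ with sides $V_1,V_2$ and a vertex set $U$, let
\[\df(U)=|U\cap V_1|-\mu(\Gamma[U]).\]
This changes by at most $1$ when a vertex is added to $U$ or removed from it. The first property in the next lemma is known as bounded indistinguishability \cite{BIVW}.

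\begin{lemma}\label{lem:cube}
For every large $D$ there are a bipartite graph $\Gamma$ with $2^D$ vertices on each side and two distributions $\mathcal U_{\rm o},\mathcal U_{\rm c}$ on its vertex subsets such that:
\begin{enumerate}
\item the two distributions have the same marginal on any $d=\lfloor D^{1/24}\rfloor$ vertices;
\item $\E_{\mathcal U_{\rm o}}\df(U)$ and $\E_{\mathcal U_{\rm c}}\max\{0,2^{D-3}-\df(U)\}$ are both $O(D^{-1/48})\cdot2^D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $q=8\lceil D^{3/8}\rceil$. Let $V_1$ and $V_2$ be copies of $\{0,1\}^D$, and join $x\in V_1$ to $x'\in V_2$ when their Hamming distance is at most $q/8$. For $\phi,a_1,\dots,a_D\in\mathbb R/\mathbb Z$, let $h(x)=\phi+\sum_ia_ix_i$. With $\mathcal I=[-\frac18,\frac18)$, define
\[U^*=\{x\in V_1:h(x)\in\mathcal I\}\cup\{x\in V_2:h(x)-\tfrac12\in\mathcal I\}.\]
We take $\phi$ uniform and draw the $a_i$ independently from one of two distributions:
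\begin{itemize}
\item under $P_{\rm c}$, the value is $\pm1/q$, each with probability $1/2$;
\item under $P_{\rm o}$, the value is $\pm4/q$, each with probability $1/32$, and $0$ otherwise.
\end{itemize}

\emph{Step 1: the two cases have different matchings.} The cube $\{0,1\}^l$ can be partitioned into $\binom l{\lfloor l/2\rfloor}\le2^l/\sqrt l$ chains, in which each step turns one coordinate from $0$ to $1$ \cite{dBTK}. We use such chains after reflecting the coordinates with negative $a_i$.

Under $P_{\rm c}$, the values of $h$ at adjacent vertices differ by at most $1/8$. So $\Gamma[U^*]$ has no edges. Along a chain, $h$ increases in steps of $1/q$, so exactly a quarter of any $q$ consecutive points have $h\in\mathcal I$. Hence $\df(U^*)\ge\frac14(1-q/\sqrt D)2^D\ge2^{D-3}$.

Under $P_{\rm o}$, at least $D/32$ of the $a_i$ are nonzero, except with probability $e^{-\Omega(D)}$. Partition each subcube spanned by these coordinates into chains. There are at most $2^D\sqrt{32/D}$ chains in total. Match $x\in V_1$ to the point of $V_2$ that is $q/8$ steps further along its chain, if there is one. This increases $h$ by exactly $1/2$, so vertices of $U^*$ are matched to vertices of $U^*$. Hence $\df(U^*)\le\frac q8\cdot2^D\sqrt{32/D}=O(D^{-1/8})2^D$.

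\emph{Step 2: equalizing the low Fourier coefficients.} The difference of the $j$th Fourier coefficients of $P_{\rm c}$ and $P_{\rm o}$ is
\[\theta_j=\cos\frac{2\pi j}q-\frac{15}{16}-\frac1{16}\cos\frac{8\pi j}q=O(j^4/q^4),\]
because the constant and quadratic terms cancel. The real function $\psi(t)=\sum_{|j|\le d^2}\theta_je^{2\pi ijt}$ has mean zero. It satisfies $|\psi|\le\sigma$ for some $\sigma=O(d^{10}/q^4)=O(D^{-13/12})$. Therefore
\[P'_{\rm c}=\frac{P_{\rm c}+\sigma\,dt}{1+\sigma},\qquad P'_{\rm o}=\frac{P_{\rm o}+(\sigma+\psi(t))\,dt}{1+\sigma}\]
are probability distributions, and their Fourier coefficients agree for $|j|\le d^2$. From now on we draw the $a_i$ from $P'_{\rm c}$ or $P'_{\rm o}$. This changes the distribution of $h$ by at most $D\sigma=O(D^{-1/12})$ in total variation.

\emph{Step 3: smoothing the interval.} Let $g$ be the Fej\'er mean of degree $d$ of the indicator $1_{\mathcal I}$. It is a trigonometric polynomial with values in $[0,1]$, and $\int|g-1_{\mathcal I}|=O(\frac{\log d}d)=O(D^{-1/48})$. Given $h$, put each $x\in V_1$ into $U$ with probability $g(h(x))$, and each $x\in V_2$ with probability $g(h(x)-\frac12)$, all independently. This defines $\mathcal U_{\rm c}$ and $\mathcal U_{\rm o}$. Each $h(x)$ is uniform, so $\E|U\triangle U^*|=O(D^{-1/48})2^D$. Together with Steps 1 and 2, this gives the second property.

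For the first property, take distinct vertices $x^1,\dots,x^l$ with $l\le d$. Expand $g$ in the probability that all of them lie in $U$. The result is a fixed linear combination of the terms
\[\E\,e^{2\pi i\phi(j_1+\dots+j_l)}\cdot\prod_{r=1}^D\E\,e^{2\pi ia_r(j_1x^1_r+\dots+j_lx^l_r)},\qquad|j_1|,\dots,|j_l|\le d .\]
Each frequency in the product has absolute value at most $d^2$. So the probability is the same in both cases. By inclusion--exclusion, these probabilities determine the marginals.
\end{proof}

\subsection{Amplifying a Switch}
\begin{lemma}\label{lem:amp}
Let $L$ be sufficiently large and let $D=\lfloor L/2\rfloor-1$. From an $(N,s,\eta,L)$-switch one can construct an $(N',s',\eta',L')$-switch with
\[N'=2^{D+1}(N+s),\qquad s'=2^{D-3}s,\qquad\eta'=32\eta+L^{-1/50},\qquad L'=L^{26/25}.\]
\end{lemma}
\begin{proof}
Take $\Gamma$ from Lemma~\ref{lem:cube}, and let $X$ be its whole blow-up. The new switch graph is $G=G(X,U)$, where $U\sim\mathcal U_{\rm o}$ in the open case and $U\sim\mathcal U_{\rm c}$ in the closed case. Its port set $P'$ is the union of the bundles of $V_1$.

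Deleting $P'$ destroys all edges of $X$. So \eqref{eq:gain} and Lemma~\ref{lem:attach} give
\[\mu(G-P')=\sum_v\mu(F_v)+s|V_2\setminus U|\pm\Err,\qquad\mu(G)=b+s\mu(\Gamma[U])\pm\Err .\]
It follows that $\mu(G-P')+|P'|-\mu(G)=s\df(U)\pm2\Err$. Since $\E\Err\le16\eta s'$, Lemma~\ref{lem:cube} gives the first switch property with the stated $\eta'$.

For the second property, let $\lambda=2^{-L}$. The sample distributions of the old switch can be written as $(1-\lambda)Q+\lambda Q_{\rm o}$ and $(1-\lambda)Q+\lambda Q_{\rm c}$, with a common part $Q$. So we can generate the sample of $G$ as follows. Mark each vertex of $\Gamma$ independently with probability $\lambda$. For unmarked $v$, draw the sample of $F_v$ from $Q$. For marked $v$, draw it from $Q_{\rm o}$ or $Q_{\rm c}$ according to whether $v\in U$. The edges outside the graphs $F_v$ do not depend on $U$.

If at most $d$ vertices are marked, the outcome has the same distribution under $\mathcal U_{\rm o}$ and $\mathcal U_{\rm c}$. More than $d$ are marked with probability at most
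\[(2^{D+1}\lambda)^{d+1}\le2^{-L(d+1)/2}\le2^{-L^{26/25}}.\qedhere\]
\end{proof}

\subsection{Proof of the Lower Bound}
We combine the amplified switch with Ruzsa--Szemer\'edi graphs, as in \cite{GKK,AB}.

\begin{thm}[\cite{FLNRRS}, see also \cite{GKK}]\label{thm:RS}
There is $c_0>0$ such that, for every large $Z$, some bipartite graph on $Z$ vertices is an edge-disjoint union of $t\ge Z^{c_0/\log\log Z}$ induced matchings, each of size $\lceil c_0Z\rceil$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
\emph{The switch.} Let $a$ be a sufficiently large absolute constant, and let $r$ be the largest integer with $15(32a)^r\le c_0/(400\eps)$. Thus $r=\Theta(\log(1/\eps))$. Start from Lemma~\ref{lem:base} with $L=a^r$, and apply Lemma~\ref{lem:amp} $r$ times. Each application multiplies $N/s$ by at most $32$. We obtain an $(N,s,\eta,L)$-switch with
\[\frac Ns\le\frac{c_0}{400\eps},\qquad\eta\le32^ra^{-r/50}\le\frac{c_0}{10^4},\qquad\log L=(26/25)^r\,r\log a,\qquad N\le2^{O(L)}.\]
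In particular, $\eps^{-\Omega(1)}\le\log L=o(1/\eps)$.

\emph{The input.} Apply Theorem~\ref{thm:RS} with $Z=\lfloor2^{L/2}\rfloor$, so that $t\ge2^{\sqrt L}$. We have $Z(N+s)\le2^{2^{1/\eps}}\le n$. Let $\Gamma$ consist of $\lfloor n/(Z(N+s))\rfloor$ disjoint copies of this graph, which we call \emph{blocks}. In each block choose one of the $t$ matchings independently and uniformly, and let $U$ be the set of endpoints of the chosen matchings.

Call the edges of the blow-up of $\Gamma$ \emph{slots}. Let $\mathcal S$ be the set of slots belonging to the chosen matchings, and let $S=|\mathcal S|$. Then $S\ge c_0ns/(4N)\ge100\eps n$. Let $X$ contain each slot independently with probability $2/3$. The input is $G=G(X,U)$, padded with isolated vertices. The chosen matchings are induced, so $X[U]=X\cap\mathcal S$ is a matching.

Let $A_e$ and $B_e$ indicate that slot $e$ is an edge held by Alice or by Bob, respectively. Given $B=(B_e)_e$, the variables $A_e$ with $B_e=0$ are independent uniform bits. Let $Y$ be the set of Alice's edges that are not slots. By averaging, we may assume that the protocol is deterministic. We allow Alice's message $\Pi$ to be any function of $(A,B,Y)$. In particular, she may know the number of edges.

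Let $\mathcal Q$ consist of $B$, the chosen matchings, all the graphs $F_v$, and the assignment of the non-slot edges to the parties. Bob's input and $Y$ are functions of $\mathcal Q$. We estimate the mutual information $I(A_{\mathcal S};\Pi\mid\mathcal Q)$ from both sides.

\emph{Bob learns many chosen slots.} We have $\E\Err\le\eta S/c_0$, so $\Err\le S/200$ with probability at least $0.98$. With probability at least $0.99$, Alice holds at least $0.3S$ slots of $\mathcal S$. Suppose that both events hold and the protocol succeeds. By Lemma~\ref{lem:attach}, its output misses at most $\eps n+2\Err\le S/50$ edges of $X[U]$.

So with probability at least $1/2$, the following event $\mathcal E$ occurs: Bob outputs at least $S/4$ slots $e\in\mathcal S$ with $B_e=0$, and all such slots in his output have $A_e=1$. His output is a function of $(\Pi,\mathcal Q)$. On $\mathcal E$, it therefore fixes at least $S/4$ of the uniform bits in $A_{\mathcal S}$. Revealing whether $\mathcal E$ occurs costs one bit, so
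\begin{equation}\label{eq:infolow}
I(A_{\mathcal S};\Pi\mid\mathcal Q)\ge S/8-1 .
\end{equation}

\emph{Alice cannot aim at the chosen slots.} Order the slots. For each value of $(B,Y)$, let $\iota_e\in[0,1]$ be the value of $I(A_e;\Pi\mid A_{<e})$ conditioned on it. By the chain rule, $\sum_e\iota_e\le|\Pi|$. The $A_e$ are conditionally independent, so $\Pi$ carries at most $\sum_{e\in\mathcal T}\iota_e$ information about $A_{\mathcal T}$, for any fixed set $\mathcal T$ of slots. Moreover, $(A,\Pi)$ is independent of $\mathcal Q$ given $(B,Y)$, and $\mathcal S$ is independent of $B$ given $Y$. Hence
\[I(A_{\mathcal S};\Pi\mid\mathcal Q)\le\E\sum_e\Pr[e\in\mathcal S\mid Y]\,\iota_e\le\frac{|\Pi|}t+\sum_e\E\Bigl|\Pr[e\in\mathcal S\mid Y]-\frac1t\Bigr| .\]

Let $j^*$ be the index of the matching chosen in one block. Changing $j^*$ changes the mode of at most $Z$ switches, and so it moves the distribution of $Y$ by at most $Z2^{-L}$ in total variation. Therefore $\sum_j\E|\Pr[j^*=j\mid Y]-1/t|\le2Z2^{-L}$. Summing over slots and blocks gives
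\begin{equation}\label{eq:infoup}
I(A_{\mathcal S};\Pi\mid\mathcal Q)\le|\Pi|/t+2^{1-L/2}S .
\end{equation}

By \eqref{eq:infolow} and \eqref{eq:infoup}, $|\Pi|\ge tS/10\ge10\eps\,2^{\sqrt L}\,n$. Since $\log L\ge\eps^{-\Omega(1)}$, this is at least $2^{2^{\eps^{-c}}}n$ for an absolute constant $c>0$ and all small $\eps$.
\end{proof}

\appendix
\section{Omitted Proofs}

\subsection{Proof of Lemma~\ref{lem:local}}\label{app:local}
We use short augmentations, as in \cite{PS,NO}. A \emph{move} is a nonempty matching of at most $8k$ edges whose vertices are pairwise within distance $16k$ in $X$. Its gain with respect to a matching $M$ is its value minus the value of the edges of $M$ that touch it. Applying a move deletes those edges and adds its own. A move shares a vertex with at most $P=(\Delta+1)^{O(k^2)}$ moves.

Start with $M=\emptyset$. In each step, activate every move independently with probability $p=1/(2P)$. Apply all active moves that have positive gain and share no vertex with another active move. A move of positive gain is applied with probability at least $p/2$, and the value of $M$ grows by at least the sum of the applied gains.

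Let $M^*$ be an optimal matching. In each component of $M\cup M^*$ with at least $2k$ edges of $M^*$, split these edges into consecutive groups of between $2k$ and $4k$ edges. Delete the least valuable edge of each group. In each resulting component, the remaining edges of $M^*$ form a move, if there are any. The gains of these moves sum to at least $(1-\frac1{2k})\mu_c(X)-c(M)$.

So each step shrinks $(1-\frac1{2k})\mu_c(X)-\E c(M)$ by a factor of $1-p/2$ or better. After $\lceil\frac2p\ln(2k)\rceil$ steps we have $\E c(M)\ge(1-1/k)\mu_c(X)$. Let $z_e=\Pr[e\in M]$. Each step looks only to distance $O(k)$, which gives the bound on the radius. \qed

\subsection{Proof of Lemma~\ref{lem:comp}}\label{app:comp}
Let $n_j$ be the matching number of the edges of weight at least $\rho^j$. Let $M_g$ be the greedy matching that scans the edges by decreasing weight. Every edge touches an edge of $M_g$ that is at least as heavy. Since $\rho\ge2$, it follows that
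\begin{align*}
\sum_j\rho^jn_j&\le2\sum_{e\in M_g}\ \sum_{j:\rho^j\le w_e}\rho^j\le4\mu_w(G),\\
\sum_j\mu_w(G_j)&\le2\sum_{e\in M_g}\ \sum_{j:\rho^{j-1}\le w_e}\min\{w_e,\rho^{j+2}\}\le10\mu_w(G).
\end{align*}

Start with a maximum weight matching $S$, and process the nonempty classes one at a time. When processing $G_j$, call an edge \emph{central} if its weight lies in $[\rho^j,\rho^{j+1})$. Call it \emph{heavy} if its weight is at least $\rho^{j+2}$, and \emph{light} if its weight is below $\rho^{j-1}$.

Along each path or cycle of $S\triangle T_j$, list the central, heavy and light edges of $S$ in order. Wherever a central edge is next to a heavy edge in this list, delete the central edge from $S$. Wherever a central edge is next to a light edge, delete the light edge. This costs at most
\[2\rho^{j+1}n_{j+2}+2\rho^{j-1}n_j=2\eps(\rho^{j+2}n_{j+2}+\rho^jn_j).\]

After these deletions, a component of $S\triangle T_j$ that contains a central edge of $S$ lies entirely in $G_j$. In all such components, replace the edges of $S$ by those of $T_j$. This costs at most $\eps'\mu_w(G_j)$, because the opposite replacement would turn $T_j$ into another matching of $G_j$.

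Now every central edge of $S$ belongs to $T_j$, and later steps add only edges of the matchings $T_i$. So at the end $S\subseteq\bigcup_jT_j$. The total cost is at most $(16\eps+10\eps')\mu_w(G)$. \qed

\end{document}
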